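# Separation of variables and the Gelfand–Kirillov problem for elliptic algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the skew fields of fractions of the Feigin–Odesskii elliptic algebras $Q_{n,k}(E,\eta)$ for $2n\eta\ne0$. Put $c=\gcd(n,k+1)$. If $c=1$, the function skew field of $Q_{n,k}$ is that of a product of $(n-1)/2$ Sklyanin planes, and so does not depend on $k$. For arbitrary $c$ the same holds after a finite extension of the centre, with $(n-c)/2$ planes and $c-1$ central variables. The proof separates variables by means of chains of vector bundles on $E$. We also solve the Noether problem for elliptic difference operators of type $A$.

## 1. Introduction

The purpose of this paper is to separate variables in the elliptic algebras $Q_{n,k}(E,\eta)$ of Feigin and Odesskii [FO1]. These algebras deform the polynomial ring in $n$ variables. Their relations come from Belavin's $R$-matrix [Be], and they include the algebras generated by elliptic Lax operators [O].

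Our starting point is the thesis [Si]. It applies Sklyanin's separation of variables [Sk] to the Toda chain. Its last part, joint with Pakuliak and Rubtsov, asks how the constructions attached to Felder's dynamical $R$-matrix are related to the Feigin–Odesskii algebras. Here we use Felder's $R$-matrix to separate variables in all these algebras.

In algebraic terms, a complete separation of variables identifies the skew field of fractions of an algebra with a skew field of difference operators. The prototype is the theorem of Gelfand and Kirillov that $U(\mathfrak{gl}_n)$ is birational to a Weyl algebra over a polynomial ring [GK1]. For semisimple Lie algebras they proved the same after a finite extension of the centre [GK2]. Analogues for finite $W$-algebras of type $A$ and for $U_q(\mathfrak{gl}_n)$ were proved in [FMO], [FH].

The elliptic case is understood in dimension two. The function skew field $\mathcal S$ of the Sklyanin plane $Q_{3,1}$ is a basic entry in Artin's conjectural list of noncommutative surfaces [Ar]. It is also the function skew field of noncommutative quadrics [PV], and it can be described by symmetric difference operators, see [R]. In higher dimension, birational maps between the Poisson limits were studied in [FO2], [P1], and homological properties of the algebras in [TV], [CKS]. We know of no description of the skew field for general $n$ and $k$.

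Let $F_{n,k}$ be the skew field of fractions of degree zero of $Q_{n,k}(E,\hbar/n)$, and put
$$c=\gcd(n,k+1),\qquad r=\frac{n-c}2 .$$
We prove that
$$F_{n,k}\cong\operatorname{Frac}(\mathcal S^{\otimes r})\qquad\text{if }c=1,$$
where $\mathcal S=F_{3,1}$ with the same $E$ and $\hbar$. For any $c$, a finite extension of the centre turns $F_{n,k}$ into $\operatorname{Frac}\big(\mathcal S^{\otimes r}\otimes\mathbb C(E^{c-1})\big)$. The only assumption is $2\hbar\neq0$ in $E$. So the Sklyanin plane plays the role of the first Weyl algebra for the whole family.

Several ingredients are known. Formula (2.4) is a form of the functional realization in [O, §5]; for $k=1$ it is due to [SU], [FP]. The homomorphisms of Section 3 are of the kind that Feigin and Odesskii obtain from exchange algebras, and for $k=1$ they include their bosonization [O, §2.3]. Passing through symmetric difference operators and a Noether problem is the strategy of [FMO], [FH]. What we add is a choice of representation with exactly $r$ degrees of freedom, the proof that it is birational, and the solution of the elliptic Noether problem.

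Section 2 recalls the $R$-matrix. In Section 3 we attach a difference representation to a chain of lattice points. In Section 4 we interpret it as a chain of vector bundles over a skew field. Section 5 proves that the separated variables are complete. Section 6 contains the solution of the Noether problem and the main theorem.

## 2. The Belavin $R$-matrix and elliptic algebras

**2.1. Theta functions.** Let $\Gamma=\mathbb Z+\tau\mathbb Z$, $E=\mathbb C/\Gamma$ and $e(x)=e^{2\pi ix}$. Fix $\hbar$ with $2\hbar\notin\Gamma$. Let $\theta$ be the odd theta function with
$$\theta(u+1)=-\theta(u),\qquad\theta(u+\tau)=-e(-u-\tau/2)\theta(u),\qquad\theta'(0)=1 .$$
The kernel $\varphi(u,v)=\theta(u+v)/\theta(u)\theta(v)$ is symmetric and $1$-periodic. It satisfies $\varphi(u+\tau,v)=e(-v)\varphi(u,v)$ and $\varphi(-u,-v)=-\varphi(u,v)$. A meromorphic function is *elliptic* if it is $\Gamma$-periodic in each variable.

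**2.2. The algebras.** Let $\gcd(n,k)=1$. A *space of type $(n,k)$* is an $n$-dimensional space $V$ with invertible operators $A,B$ such that $AB=e(k/n)BA$. It is unique up to isomorphism and rescaling of $A,B$.

Its $R$-matrix is the meromorphic function $R(u)\in\operatorname{End}(V\otimes V)$ with simple poles on $\Gamma$ only, with residue $1$ at $u=0$, and such that
$$R(u+1)=A_2R(u)A_1^{-1},\qquad R(u+\tau)=e(-\hbar/n)B_2R(u)B_1^{-1}.\tag{2.1}$$
It exists and is unique. Indeed, multiply $R$ on the left by the flip and expand its first factor in common eigenvectors of $\operatorname{Ad}A$ and $\operatorname{Ad}B$. Each coefficient is a section of a nontrivial line bundle of degree zero with one prescribed simple pole.

By uniqueness, $R$ commutes with $A\otimes A$ and $B\otimes B$. Its transpose is the $R$-matrix of $(V^*,A^T,B^T)$, which has type $(n,-k)$. For $n=1$ we have $R(u)=\varphi(u,\hbar)$.

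For $n>k\ge1$ the elliptic algebra is
$$Q=Q_{n,k}(E,\hbar/n)=T(V)/(\operatorname{im}R(-\hbar)).\tag{2.2}$$
This is the usual definition. Take the operator $R_{\hbar/n}(z)$ of [CKS], divide it by its scalar prefactor and put $z=-u/n$. By the transformation rules in [CKS, §2], the result is a constant multiple of $R(u)$. We use one theorem of [CKS]: if $2\hbar\notin\Gamma$, then $\operatorname{im}R(-\hbar)$ has dimension $\binom n2$.

**2.3. Functional realization.** Let $k\ge1$ be coprime to $n$, not necessarily less than $n$. Let $(V',A',B')$ have type $(k,-n)$ and $R$-matrix $R'$. Let $V$ be the space of entire functions $f:\mathbb C\to V'$ with
$$f(y+1)=A'f(y),\qquad f(y+\tau)=e(-ny/k)B'f(y).\tag{2.3}$$
These are the sections of a stable bundle of rank $k$ and degree $n$, so $\dim V=n$. Put $\kappa=k/n$ and $\eta=\hbar/n$. The operators
$$(Af)(y)=f(y+\kappa),\qquad(Bf)(y)=e(y)f(y+\kappa\tau)$$
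make $V$ a space of type $(n,k)$.

**Proposition 2.1.** *For $G\in V\otimes V$ and $u=z_2-z_1$,*
$$\begin{aligned}(R(u)G)(y_1-\kappa z_1,\,y_2-\kappa z_2+\eta)={}&\varphi(y_1-y_2,u)\,G(y_1-\kappa z_2,\,y_2-\kappa z_1+\eta)\\&+R'(y_2-y_1)\,G(y_2-\kappa z_2,\,y_1-\kappa z_1+\eta).\end{aligned}\tag{2.4}$$

**Proof.** We may take $z_1=0$. Regard (2.4) as the definition of an operator $\tilde R(u)$. The poles at $y_1=y_2$ cancel. Both terms on the right acquire the factor $A'_j$ under $y_j\to y_j+1$. Under $y_1\to y_1+\tau$ they acquire $e(-ny_1/k)B'_1$, and under $y_2\to y_2+\tau$ they acquire $e(-ny_2/k+u-\hbar/k)B_2'$. Hence $\tilde R(u)$ preserves $V\otimes V$.

The poles of $\tilde R$ are simple and lie on $\Gamma$, and the residue at $0$ is $1$. The substitution $u\to u+1$ gives $A_2^{-1}\tilde R(u+1)=\tilde R(u)A_1^{-1}$. Since $f(y-\kappa\tau)=e(y-\kappa\tau)(B^{-1}f)(y)$, the substitution $u\to u+\tau$ gives $e(\eta)B_2^{-1}\tilde R(u+\tau)=\tilde R(u)B_1^{-1}$. So $\tilde R=R$. ∎

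## 3. Representations by difference operators

**3.1. Exchange relations.** Let $\mathcal K$ be the field of meromorphic functions of the variables in use. Let $\mathcal D$ be the skew Laurent polynomial ring over $\mathcal K$ in finitely many commuting translation operators. It is a noetherian domain. For a variable $x$ we write $T_xg(x)=g(x-\hbar)T_x$. The variables called $z$ and $y$ are never shifted.

For linear maps $X,X':V\to\mathcal D$ put $XX'(v\otimes v')=X(v)X'(v')$. When a map is applied to a vector with coefficients in $\mathcal K$, these coefficients are placed on the left. For $\lambda=(\lambda_1,\dots,\lambda_m)$ put
$$\lambda_{ab}=\lambda_a-\lambda_b,\qquad\Delta_a(\lambda)=\prod_{b\ne a}\theta(\lambda_{ab}).$$

An *exchange family* for $V$ consists of maps $X_1,\dots,X_m:V\to\mathcal D$ such that $X_a$ shifts $\lambda$ in the same way as $T_{\lambda_a}$, and
$$X_aX_bR(\lambda_{ba})=\varphi(\lambda_{ba},\hbar)X_bX_a\quad(a\ne b),\qquad X_aX_aR(-\hbar)=0.\tag{3.1}$$
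For $V=\mathbb C$ we may take $X_a=T_{\lambda_a}$.

**Lemma 3.1.** *Let $V,V'$ be as in 2.3, let $X_a$ be an exchange family for $V'$, and let $x$ be a new variable. Put*
$$L_a(z)f=\Delta_a(\lambda)^{-1}X_a\Big(f\big(\lambda_a-\tfrac{kz+x}n\big)\Big)T_x,\qquad f\in V .$$
*Then, for $u=z_2-z_1$ and $a\ne b$,*
$$\begin{aligned}L_a(z_1)L_b(z_2)R(u)&=\varphi(\lambda_{ab},u)L_a(z_2)L_b(z_1)+\varphi(\lambda_{ab},\hbar)L_b(z_2)L_a(z_1),\\ L_a(z_1)L_a(z_2)R(u)&=\varphi(\hbar,u)L_a(z_2)L_a(z_1).\end{aligned}\tag{3.2}$$

The coefficients in (3.2) are the entries of Felder's $R$-matrix.

**Proof.** First omit the factor $\Delta_a^{-1}$. Apply $X_aX_b$ to (2.4) with $y_1=\lambda_a-x/n$ and $y_2=\lambda_b-\hbar\delta_{ab}-x/n$, and use (3.1). This gives (3.2) with $\varphi(\lambda_{ba},\hbar)$ in place of $\varphi(\lambda_{ab},\hbar)$. The shift $T_{\lambda_a}$ multiplies $\Delta_b$ by $\theta(\hbar)\varphi(\lambda_{ba},\hbar)$, so restoring the factor gives (3.2). ∎

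**3.2. Chains.** Fix $d$ with $0<d<n$ and $kd\equiv-1\pmod n$. A *chain* is a sequence of lattice points
$$P_0=(n,d),\ P_1,\dots,P_N,\ P_{N+1}=(0,1),\qquad P_i=m_iv_i,\quad v_i=(k_i,d_i),$$
where $k_i>0$ for $i\le N$, $\det(v_{i-1},v_i)=1$, and no two consecutive integers $m_i\geq1$ both exceed $1$. Define integers $n_i$ by $v_{i-1}+v_{i+1}=n_iv_i$. Let $\gamma$ be the linear form with $\gamma(P_0)=\gamma(P_{N+1})=1$.

We have $k_N=1$. Put $V_N=\mathbb C$ with $A=B=1$. Let $V_{i-1}$ be the space (2.3) of $V_i$-valued functions of dimension $k_{i-1}$. This makes sense because $V_i$ has type $(k_i,k_{i+1})$ and $k_{i+1}\equiv-k_{i-1}\pmod{k_i}$. Since $k_1\equiv k\pmod n$, we may take $V=V_0$.

For $f\in V$ put
$$\Phi_f(\mu_1,\dots,\mu_N)=f(y_1)(y_2)\cdots(y_N),\qquad y_i=\mu_i-\frac{k_i}{k_{i-1}}\mu_{i-1},$$
with $\mu_0=\mu_{N+1}=0$. By (2.3) and the formulas for $A$ and $B$, this function is $1$-periodic and
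$$\Phi_f(\dots,\mu_i+\tau,\dots)=\mathrm{const}\cdot e(-n_i\mu_i+\mu_{i-1}+\mu_{i+1})\,\Phi_f,\tag{3.3}$$
with a constant independent of $f$.

For $1\le i\le N$ take a *column* of variables $\mu^{(i)}=(\mu^{(i)}_1,\dots,\mu^{(i)}_{m_i})$, with shifts $T^{(i)}_a$. Let $U$ translate every $\mu_a^{(i)}$ by $\gamma(v_i)\hbar$.

**Proposition 3.2.** *The following formula defines a homomorphism $\rho:Q\to\mathcal D$:*
$$\rho(f)=\sum_{a_1,\dots,a_N}\frac{\Phi_f(\mu^{(1)}_{a_1},\dots,\mu^{(N)}_{a_N})}{\prod_i\Delta_{a_i}(\mu^{(i)})}\;T^{(1)}_{a_1}\cdots T^{(N)}_{a_N}U.\tag{3.4}$$

**Proof.** By descending induction we construct an exchange family of size $m_i$ for $V_i$, in variables $\lambda^{(i)}$. Start with the shifts for $V_N$. Given the family for $V_i$, take the operators $L_a$ of Lemma 3.1, with a new variable $x_i$, and put
$$X_b=\sum_aL_a(\lambda_b^{(i-1)})\,T_{\lambda_b^{(i-1)}} .$$
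The sum of all relations (3.2) at $u=-\hbar$ gives $X_bX_bR(-\hbar)=0$. If $m_{i-1}>1$, then $m_i=1$, and the second line of (3.2) gives the other relations (3.1).

For $i=0$ we obtain a homomorphism of $Q$. Put $\beta_0=\lambda^{(0)}$, $\beta_i=(k_i\beta_{i-1}+x_i)/k_{i-1}$ and $\mu_a^{(i)}=\lambda_a^{(i)}-\beta_i$. Every term of the homomorphism shifts $\beta_i$ by $-\gamma(v_i)\hbar$, because $k_{i-1}\gamma(v_i)-k_i\gamma(v_{i-1})=1$. In the variables $\mu$ we get (3.4). ∎

**3.3. Two chains.** Consider a broken line from $(n,d)$ to $(0,1)$, lying in the angle between these vectors. Assume that each edge $PP'$ is primitive and has $\nu=\det(P,P')>0$. In a suitable oriented lattice basis, $P=(\nu,a)$ and $P'=(\nu,a+1)$.

If $a\equiv0$ or $a\equiv-1\pmod\nu$, the edge satisfies the conditions in the definition of a chain. Otherwise choose $P''=(\nu+1,b)$ so that $\nu_1=\det(P,P'')\equiv-a\pmod\nu$ lies between $2$ and $\nu-1$. With $\nu_2=\det(P'',P')$ we have
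$$\nu_1+\nu_2=\nu+1,\qquad 0<\nu_1,\nu_2<\nu,\qquad\det(P''-P,\,P'-P'')=1.\tag{3.5}$$
Insert $P''$ between $P$ and $P'$. After finitely many insertions we obtain a chain.

The *main chain* is obtained in this way from the sequence of all lattice points of the segment from $(n,d)$ to $(0,1)$. This segment has $\gcd(n,d-1)=c$ primitive edges. The *auxiliary chain* is obtained from $(n,d),(n,d+1),\dots,(n,n),(0,1)$; it has $P_N=(n,n)$.

**Lemma 3.3.** *For the main chain, the points $jv_i$ with $0<j<m_i$ are exactly the interior lattice points of the triangle $0P_0P_{N+1}$. Hence $\sum(m_i-1)=r$. Moreover, $n_i>m_i$ whenever $m_i>1$.*

**Proof.** The triangles $PP''P'$ added by the insertions contain no lattice points except their vertices. Every lattice point of a triangle $0P_{i-1}P_i$ lies on one of its two sides through $0$. This proves the first claim, and Pick's formula gives the second.

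All vertices of the chain satisfy $\gamma\ge1$, while $(m_i-1)\gamma(v_i)<1$. If $m_i>1$, then $n_i\gamma(v_i)=\gamma(P_{i-1})+\gamma(P_{i+1})\ge2$. So $n_i>2(m_i-1)\geq m_i$. ∎

## 4. Chains of vector bundles

**4.1. Stable objects.** We use the following standard facts [At], [P2], valid over any field containing $\mathbb C$. A *stable object* is a shift of a geometrically stable sheaf on $E$. Its class (rank, degree) is primitive. Its *phase* $\phi$ is the argument of the class divided by $\pi$, lifted so that $[1]$ adds $1$.

- Stable objects of a given phase are classified by their determinant, a point of $E$ which we call the *parameter*. An object is defined over any field over which its parameter is defined.
- If $0<\phi(S')-\phi(S)<1$, then $\dim\operatorname{Hom}(S,S')=\det([S],[S'])$. If $\phi(S')<\phi(S)$, then $\operatorname{Hom}(S,S')=0$. Non-isomorphic stable objects of the same phase have no morphisms or extensions.
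- Autoequivalences realize every element of $SL_2(\mathbb Z)$ on classes, and can be chosen to act on parameters by $x\mapsto\pm x+\mathrm{const}$.
- For a stable bundle $W$ of rank $s$, the bundle $\mathcal End\,W$ is the sum of all line bundles of order dividing $s$.

For $0\le i\le N$ let $\mathcal U_i(\mu)$ be the bundle whose sections are the $V_i$-valued functions with
$$\sigma(z+1)=A^{d_i}\sigma(z),\qquad\sigma(z+\tau)=\kappa_i\,e\big(-(d_iz+\mu)/k_i\big)B^{d_i}\sigma(z).$$
It is stable of class $v_i$, with parameter $\mu+\mathrm{const}$. Define
$$\psi_i:\mathcal U_{i-1}(\mu)\to\mathcal U_i(\mu'),\qquad(\psi_i\sigma)(z)=\sigma(z)\Big(\mu'+d_iz-\frac{k_i}{k_{i-1}}(\mu+d_{i-1}z)\Big).$$
By (2.3) and $\det(v_{i-1},v_i)=1$, the function $\psi_i\sigma$ has the required multipliers up to a constant. We choose the constants $\kappa_i$ successively so that each $\psi_i$ is a morphism.

Let $\psi_{N+1}:\mathcal U_N(\mu)\to\mathcal O_0$ be evaluation at $0$. Then $f\mapsto\Phi_f$ is the functional on the fibre $V$ of $\mathcal U_0(0)$ at $0$ given by $\psi_{N+1}\cdots\psi_1$. When the $\mu$'s are variables, all these bundles and morphisms are defined over $\mathcal K$.

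**4.2. Sheaves over a skew field.** Let $w_i$ be the sum of the variables of column $i$, and put $w_0=w_{N+1}=0$. Let $\Bbbk$ be the field of elliptic functions of the $w_i$. Let $D\subset\operatorname{Frac}\mathcal D$ be the skew field generated by $\mathcal K$ and all $T_a^{(i)}(T_b^{(i)})^{-1}$. Functions of the $w_i$ are central in $D$.

An *object over* a skew subfield $D'\subset D$ is a perfect complex of left $D'\otimes\mathcal O_E$-modules. We write $M_D=D\otimes_{D'}M$. If $S$ is defined over a subfield of $D'$ which is central in $D$, then
$$\operatorname{Hom}(S_D,M_D)=D\otimes_{D'}\operatorname{Hom}(S_{D'},M),\qquad\operatorname{Hom}(M_D,S_D)=\operatorname{Hom}(M,S_{D'})\otimes_{D'}D.\tag{4.1}$$
This holds because $D$ is free over $D'$ on both sides. For stable $S$ it has two consequences. The automorphisms of $S_D$ are the right multiplications by $D^\times$. If $M_D\cong S_D$, then $M\cong S_{D'}$.

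Put
$$Y_0=\mathcal U_0(0)_D,\qquad Y_i=\bigoplus_a\mathcal U_i(\mu_a^{(i)})_D,\qquad Y_{N+1}=(\mathcal O_0)_D,$$
and let $\phi_i$ be the phase of the summands of $Y_i$. For each column put $e_a=\Delta_a^{-1}T_aT_1^{-1}\in D$.

Define $Y_i\to Y_{i+1}$ as follows. If $m_i=1$, its components are the maps $\psi_{i+1}$. If $m_i>1$, its $a$-th component is $\psi_{i+1}$ followed by right multiplication by $e_a^{(i)}$; this is allowed because $m_{i+1}=1$. Let $g_{ij}:Y_i\to Y_j$ be the composite maps. Then $g_{0,N+1}$ is the functional
$$f\mapsto\rho(f)\,\big(T_1^{(1)}\cdots T_1^{(N)}U\big)^{-1}.\tag{4.2}$$

**Proposition 4.1.** *Let $P_iP_l$ be an edge of any broken line occurring in 3.3. Then the cone of $g_{il}$ is isomorphic to $(C_{il})_D$, where $C_{il}$ is a stable object over $\Bbbk$. It has class $P_l-P_i$, parameter $w_l-w_i+\mathrm{const}$, and phase between $\phi_l$ and $\phi_i+1$.*

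**Proof.** *Edges of the chain.* Let $l=i+1$. If $m_i=1$, an autoequivalence turns the map into a surjection $\mathcal L\to\bigoplus\mathcal O_{x_a}$ over $\mathcal K$, where $\mathcal L$ is a line bundle. Its cone is $\mathcal L(-\sum x_a)[1]$.

If $m_i>1$, right multiplication by $e_a$ identifies $\mathcal U_i(\mu_a)_D$ with $\mathcal U_i(\mu_a^\sharp)_D$, where $\mu^\sharp_a=e_a^{-1}\mu_ae_a$. Here $\mu_1^\sharp=\mu_1$ and $\mu_a^\sharp=\mu_a+\hbar$ for $a>1$. After this identification the map is defined over $\mathcal K$. An autoequivalence turns it into $\bigoplus\mathcal O_{x_a}\to\mathcal L[1]$ with nonzero components, whose cone is $\mathcal L(\sum x_a)[1]$.

In both cases the cone is stable and its parameter is as claimed.

*The inductive step.* Let $P_j$ be inserted into the edge $P_iP_l$. By the octahedral axiom, the cone of $g_{il}$ is an extension of $(C_{jl})_D$ by $(C_{ij})_D$, with class
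$$\varepsilon:\ (C_{jl})_D[-1]\xrightarrow{\ h'\ }Y_j\xrightarrow{\ h\ }(C_{ij})_D .$$
By (3.5), $\varepsilon$ lies in a one-dimensional space. If $\varepsilon\ne0$, we can rescale it to the nonsplit extension over $\Bbbk$. That extension is stable, being equivalent to $\mathcal L\to\mathcal L(x)\to\mathcal O_x$. So we suppose $\varepsilon=0$ and derive a contradiction.

We may tensor the whole chain with a line bundle of degree zero depending on a new central variable. This lets us treat $w_0$ as a variable too.

Let $D_-$ be generated by the functions of the columns $\le j$ and the shifts $T_aT_b^{-1}$ of the columns $<j$. Define $D_+$ in the same way with $\ge j$ and $>j$. These skew fields commute with each other. Let $D_0$ be generated by them and $\mathcal K$.

By (4.1) we may take $h$ to be defined over $D_-$. After the identification with the bundles $\mathcal U_j(\mu_a^\sharp)$, we may take $h'$ to be defined over $D_+$. So the contribution $\varepsilon_a$ of the $a$-th summand of $Y_j$ lies in $D_0\,T_1^{(j)}(T_a^{(j)})^{-1}$. These shifts are independent over $D_0$. Hence $\varepsilon_1=0$.

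Apply an autoequivalence which turns the summands of $Y_j$ into skyscrapers, the first being $\mathcal O_x$. Then $C_{ij}=W[1]$ and $C_{jl}=W'[1]$, where $W,W'$ are stable bundles and $\operatorname{Hom}(W,W')$ has one generator $s$. The first components of $h$ and $h'$ are a vector $h_1\in W_x\otimes D_-$ and a covector $h_1'\in D_+\otimes W_x'^*$. By Serre duality, $\varepsilon_1=0$ means that
$$\langle h_1',s_xh_1\rangle=0.\tag{4.3}$$

Now let $\mathcal N\in\operatorname{Pic}^0(E)$ and tensor $Y_i\to\dots\to Y_j$ with $\mathcal N$. This translates each column before $j$ by a constant and leaves column $j$ unchanged. It also multiplies each $\psi$ by a nonzero function of its two parameters. In a column before $j$, a factor $\chi(\mu_a;w)$ is absorbed by the automorphism
$$T_aT_b^{-1}\mapsto\chi(\mu_a;w)\,T_aT_b^{-1}\,\chi(\mu_b;w)^{-1}$$
together with a rescaling of the next object. The remaining factors rescale the summands of the objects.

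So the tensored chain is isomorphic to the transform of the original one by an automorphism of $D_0$ which preserves $D_-$ and is the identity on $D_+$. The isomorphism respects the summands of $Y_j$. The automorphism therefore sends $(W,h_1)$ to $(W\otimes\mathcal N,\delta h_1\delta')$ with $\delta,\delta'\in D_-^\times$. Applying it to (4.3) gives
$$\langle h_1',s^{\mathcal N}_xh_1\rangle=0\qquad\text{for all }\mathcal N,$$
where $s^{\mathcal N}$ generates $\operatorname{Hom}(W\otimes\mathcal N,W')$.

The span of the maps $s_x^{\mathcal N}$ is nonzero, because $\operatorname{Hom}(W\otimes\mathcal N(x),W')=0$ for general $\mathcal N$. It is stable under the isomorphisms of $W$ and of $W'$ with their twists by torsion line bundles. By the last fact in 4.1, these isomorphisms span $\operatorname{End}W_x$ and $\operatorname{End}W_x'$. So the span is all of $\operatorname{Hom}(W_x,W'_x)$. Its field of coefficients is central in $D_0$, and therefore $h_1=0$ or $h'_1=0$.

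If $h_1=0$, the first summand of $Y_j$ is a direct summand of $Y_i$. This is impossible: a stable object over $\mathbb C$ with phase between $\phi_i$ and $\phi_j$ has nonzero maps to the former and none to the latter. If $h_1'=0$, it is a direct summand of $Y_l$, which is impossible by the dual argument. ∎

**4.3. The skew field of fractions.** We have to check that the object we want to compute exists.

**Lemma 4.2.** *$Q$ is a domain, and $\dim Q_l=\binom{n+l-1}l$.*

**Proof.** Take the auxiliary chain. By Proposition 4.1, the cone of $g_{0N}$ is an iterated extension of skyscrapers at nonconstant points. So $g_{0N}$ is an isomorphism on the fibres at $0$.

Put $\tilde D=\operatorname{Frac}\mathcal D$ and multiply $T_a^{(N)}$ in (3.4) by a central variable $t_a$, for $1\le a\le n$. We get a homomorphism $\iota:Q\to\tilde D[t_1,\dots,t_n]$. By the previous paragraph, it sends a basis of $V$ to a left $\tilde D$-basis of the linear forms.

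Lift $\iota$ to a map $T(V)\to\tilde D\langle t_1,\dots,t_n\rangle$. For any word $\omega$ in the $t_a$ we have $\tilde D\,\omega\,\iota(V)=\bigoplus_a\tilde D\,\omega t_a$. By induction on the degree, $\tilde D\otimes T(V)\to\tilde D\langle t\rangle$ is surjective, hence bijective.

This map sends $\tilde D\otimes\operatorname{im}R(-\hbar)$ into the span of the commutators $[t_a,t_b]$. It is onto this span, since both have dimension $\binom n2$. By the same induction it matches the two ideals of relations. Thus $\tilde D\otimes Q\to\tilde D[t]$ is bijective, which gives both claims. ∎

In a graded domain of polynomial growth the homogeneous elements satisfy the Ore condition, since otherwise two of them would generate a free algebra. So we can define the *function skew field*
$$F_{n,k}=\{ab^{-1}:\ a,b\in Q_l,\ b\neq0,\ l\ge0\}.$$

## 5. Completeness of the separated variables

**5.1. Symmetric difference operators.** Let $E_0^m=\{\mu\in E^m:\sum\mu_a=0\}$. The root lattice, generated by the $T_aT_b^{-1}$, acts on it by translations. Put
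$$\mathcal S_m=\operatorname{Frac}\big(\mathbb C(E_0^m)\rtimes\mathbb Z^{m-1}\big)^{\mathfrak S_m},\qquad\mathcal S=\mathcal S_2 .$$
Thus $\mathcal S$ consists of the fractions of elliptic difference operators in one variable which are invariant under $\mu\mapsto-\mu$, $T\mapsto T^{-1}$. For Ore domains, taking invariants of a finite group commutes with taking fractions [Fa].

Consider any set of columns of sizes $m_1,\dots,m_N$. Let $K$ be the field of elliptic functions of all the variables, let $\Bbbk\subset K$ be that of the column sums $w_i$, and put $\mathfrak S=\prod\mathfrak S_{m_i}$.

For each column choose a nonzero symmetric function $\Theta$ of its variables and a nonzero function $h(y)$. Both may also depend on $w$. The operators
$$u_{ab}=\Theta\,h(\mu_a)\,T_aT_b^{-1}\,h(\mu_b)^{-1}\,\Theta^{-1}\tag{5.1}$$
of all the columns commute, and $u_{ab}u_{bb'}=u_{ab'}$. Let $\mathcal A$ be the ring generated by them and $K$. It is $\mathfrak S$-equivariantly isomorphic to the skew group ring, over $K$, of the product of the root lattices.

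Call a homomorphism $\rho:Q\to\mathcal D^{\mathfrak S}$ *separated* if $\rho(V)\subset\mathcal At$ for some such $\mathcal A$. Here $t$ is a function times a translation, and is required to normalize $\mathcal A$.

Let $F_\rho$ be the skew field generated by the ratios $\rho(f)\rho(f')^{-1}$, $f,f'\in V$. Let $D_\rho$ be generated by $F_\rho$ and $\Bbbk$. We call a separated $\rho$ *complete* if $D_\rho=(\operatorname{Frac}\mathcal A)^{\mathfrak S}$.

**Lemma 5.1.** *The homomorphism (3.4) is separated.*

**Proof.** Write $\sim$ for equality up to an elliptic factor. Comparing multipliers, we find
$$\Phi_f\sim\prod_{i<N}\theta(\mu_i-\mu_{i+1})\prod_i\chi_i(\mu_i),\qquad\Delta_a^{-1}\sim\frac{\theta(\mu_a+w)}{\theta(w)\,\theta(\mu_a)^{m+1}\prod_b\theta(\mu_b)},$$
for some functions $\chi_i$ of one variable. The neighbours of a column with $m_i>1$ are single variables. So the coefficient $\Psi_{\mathbf a}$ of the term $\mathbf a=(a_1,\dots,a_N)$ of (3.4) satisfies $\Psi_{\mathbf a}\sim\prod_i\Theta_ih_i(\mu_{a_i}^{(i)})$. Therefore $\rho(V)\subset\mathcal At$, where $t$ is any one nonzero term.

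The operator $t$ normalizes $\mathcal A$ if any two terms $\mathbf a,\mathbf b$ which differ in one column commute up to an elliptic factor. Let $q_{\mathbf a}$ be the symmetric bilinear form such that $\Psi_{\mathbf a}$ acquires the factor $\mathrm{const}\cdot e(-q_{\mathbf a}(\mu,\epsilon))$ under $\mu\to\mu+\tau\epsilon$, for integer vectors $\epsilon$. Let $s_{\mathbf a}$ be the translation vector of the term $\mathbf a$. The condition is then
$$q_{\mathbf b}(\mu,s_{\mathbf a})=q_{\mathbf a}(\mu,s_{\mathbf b}).\tag{5.2}$$

Let the indices in the column $i$ be $a\ne b$. We have $n_i\gamma(v_i)-(\gamma(v_{i-1})-1)-(\gamma(v_{i+1})-1)=2$. So, by (3.3), $\Phi_f$ contributes $2\hbar\mu^{(i)}_b$ to the left side of (5.2). The factor $\Delta_b^{-1}$ contributes $\hbar(\mu^{(i)}_a-\mu^{(i)}_b)$. All other contributions are the same on both sides. Since $\hbar(\mu^{(i)}_a+\mu^{(i)}_b)$ is symmetric in $a,b$, (5.2) holds. ∎

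We shall use Galois descent in the following form. In a $K$-vector space with a semilinear action of $\mathfrak S$, a $K^{\mathfrak S}$-subspace of invariants which spans the whole space over $K$ contains all invariants.

**Lemma 5.2.** *Let $\rho$ be separated and $K^{\mathfrak S}\subset D_\rho$. Suppose that for each column with $m>1$ we are given operators $t_a\in\mathcal K^\times T_a$ permuted by $\mathfrak S$, and a set of invariant operators whose left $K$-span is $\bigoplus Kt_a$ and whose ratios lie in $D_\rho$. Then $\rho$ is complete.*

**Proof.** Let $\xi\neq0$ belong to the given set, and put $M=(\bigoplus Kt_a)^{\mathfrak S}$. By Galois descent, $M\xi^{-1}\subset D_\rho$.

Choose linearly independent $p_1,\dots,p_m\in\mathbb C(E)$. The matrix
$$H_{\alpha\beta}=\sum_ap_\alpha(\mu_a)\,t_a\,p_\beta(\mu_a)$$
has entries in $M$ and is a product of three invertible matrices. The entries of $H^{-1}$ are invariant and span $\bigoplus Kt_a^{-1}$ over $K$. The entries of $\xi H^{-1}=(H\xi^{-1})^{-1}$ lie in $D_\rho$. Hence $M\cdot(H^{-1})_{\alpha\beta}\subset D_\rho$.

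Let $\mathcal R\subset D_\rho$ be the ring generated by $K^{\mathfrak S}$ and these products, for all columns. Then $K\mathcal R$ is the ring generated by $K$ and the $t_at_b^{-1}$. It lies in $\operatorname{Frac}\mathcal A$, and $\mathcal K\cap\operatorname{Frac}\mathcal A=K$. So $t_at_b^{-1}\in Ku_{ab}$ and $K\mathcal R=\mathcal A$. By Galois descent, $\mathcal R=\mathcal A^{\mathfrak S}$. ∎

**5.2. Recovering the chain.** For the main chain, let $\zeta$ denote the $c-1$ sums $w_i$ for which $P_i$ is an inner point of the segment $P_0P_{N+1}$. Every term of (3.4) shifts $w_i$ by $(\gamma(P_i)-1)\hbar$, so it commutes with $\zeta$.

**Proposition 5.3.** *For the main chain, $\rho$ is complete, and $F_\rho$ contains $c-1$ algebraically independent elliptic functions of $\zeta$.*

**Proof.** Let $C_1,\dots,C_c$ be the objects attached by Proposition 4.1 to the primitive edges of the segment. They have the same phase and distinct parameters. So if $P_l$ is the end of the $s$-th edge, the cone of $g_{0l}$ is $(C_1\oplus\dots\oplus C_s)_D$.

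*Descent of the chain.* Put $D'=D_\rho$. By (4.2), $g_{0,N+1}$ is defined over $D'$ after an automorphism of $Y_{N+1}$. We claim that the whole chain is isomorphic to the base change of a chain over $D'$, by an isomorphism which is the identity on $Y_0$.

We add the objects $Y_j$ one at a time. First come the lattice points of the segment, in decreasing order of $j$. Then come the inserted points, in their order of insertion. At each step $j$ lies between neighbours $i<l$ which have already been treated, and two facts hold.

- The space $\operatorname{Hom}(\operatorname{cone}g_{il},(C_{jl})_D)$ is one-dimensional. This follows from the direct sum above or from (3.5).
- $\operatorname{Hom}(Y_i,(C_{jl})_D[-1])=0$. Indeed, $\det(P_j-P_l,P_i)=\det(P_i,P_l)-\det(P_i,P_j)>0$, so $C_{jl}[-1]$ has phase less than $\phi_i$.

Let $g':Y_i'\to Y_l'$ be the model of $g_{il}$ over $D'$. The map $Y_l\to(C_{jl})_D$ factors through the cone of $g_{il}$. By the first fact and (4.1), after rescaling it comes from a map $p:Y'_l\to(C_{jl})_{D'}$ with $pg'=0$. Let $Y'_j$ be the fibre of $p$. Then $(Y'_j)_D\cong Y_j$ compatibly with the maps to $Y_l$, and $g'$ lifts to $Y_j'$. By the second fact, this lift becomes $g_{ij}$ over $D$. This proves the claim.

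*Recovering the columns.* If $m_i=1$, then by (4.1) $Y'_i$ is the base change of a stable object over $\Bbbk$. The isomorphism $(Y_i')_D\to Y_i$ is right multiplication by some $\delta_i\in D^\times$, which may be multiplied on the left by $D'^\times$. We show by induction that $\delta_i$ can be chosen to involve only the sums $w$ and the columns before $i$. We have $\delta_0=1$.

Let $l>i$ be the next index with $m_l=1$. Let $\xi_\alpha$ be the coordinates of $g_{il}$ in a basis over $\Bbbk$, with $\xi_1\ne0$. They involve only $w$ and, if $l=i+2$, the column $i+1$. So they commute with $\delta_i$. Since $\delta_i\xi_\alpha\delta_l^{-1}\in D'$, we may take $\delta_l=\delta_i\xi_1$. This continues the induction and gives
$$\xi_\alpha\xi_1^{-1}\in D'.$$

Suppose that $l=i+2$, so that $m=m_{i+1}>1$. An autoequivalence turns this part of the chain into $\mathcal L\to\bigoplus\mathcal O_{x_a}\to\mathcal L'[1]$, with $x_a=\pm\mu_a+\mathrm{const}$. The line bundle $\mathcal M=\mathcal L(-\sum x_a)$ is defined over $\Bbbk$. Hence the kernel of
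$$D\otimes_\Bbbk\operatorname{Hom}(\mathcal M,\mathcal L)\to\operatorname{Hom}(\mathcal M_D,Y_{i+1})$$
is defined over $D'$. This kernel is spanned by the section with zeros $x_1,\dots,x_m$; the factor $\delta_i$ does not change it, as it commutes with the $x_a$. So the ratios of the coordinates of that section lie in $D'$. Over $\Bbbk$ they generate the symmetric elliptic functions of the column. Doing this for each column gives $K^{\mathfrak S}\subset D'$.

By Serre duality, $\xi_\alpha=\sum_a\sigma_\alpha(x_a)\,t_aT_1^{-1}$ with $t_a$ as in Lemma 5.2. Here the rational functions $\sigma_\alpha$ form a basis of sections of $\mathcal L\otimes\mathcal L'^{-1}$. This bundle has degree $n_{i+1}>m$ by Lemma 3.3, so the matrix $\sigma_\alpha(x_a)$ has rank $m$. Lemma 5.2, applied to the operators $\xi_\alpha T_1$, shows that $\rho$ is complete.

*The central variables.* Let $c>1$. The cone of $g_{0,N+1}$ has a model $M$ over $F_\rho$. After an autoequivalence over $\mathbb C$, we have $M_D=\bigoplus_{j=1}^c(\mathcal O_{z_j})_D$. Up to sign and constants, the $z_j$ are the successive differences of the sequence $0,\zeta_1,\dots,\zeta_{c-1},0$. Their sum is constant.

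Choose a map $\mathcal O_{F_\rho}\to M$ all of whose $c$ components are nonzero. The $z_j$ are central. So the kernel argument above shows that all symmetric elliptic functions of $z_1,\dots,z_c$ lie in $F_\rho$. They have transcendence degree $c-1$. ∎

**5.3. From completeness to an isomorphism.** It remains to prove that $\rho$ is injective, and to fix the parameters $w_i$ other than $\zeta$.

**Proposition 5.4.** *Let $\rho$ be separated and complete, with $\sum(m_i-1)=r$. Suppose that $c-1$ of the sums $w_i$, denoted by $\zeta$, commute with $t$, and that $F_\rho$ contains $c-1$ algebraically independent elliptic functions of $\zeta$. Put $\Bbbk'=\mathbb C(E^{c-1})$. Then there is an embedding*
$$F_{n,k}\subset\operatorname{Frac}(\mathcal S_{m_1}\otimes\dots\otimes\mathcal S_{m_N}\otimes\Bbbk')$$
*such that $\Bbbk'$ is finite over $F_{n,k}\cap\Bbbk'$, and the larger skew field equals $F_{n,k}\Bbbk'$.*

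**Proof.** *Growth.* Put $\mathcal B_l=\Bbbk\rho(Q_l)\subset\mathcal At^l$. The graded domain $\bigoplus\mathcal B_l$ has polynomial growth over $\Bbbk$, so it is an Ore domain. By completeness, its fractions of degree zero make up $(\operatorname{Frac}\mathcal A)^{\mathfrak S}$.

Order the root lattice, so that elements of $\mathcal A$ have leading exponents. Choose a transcendence basis $\xi_1,\dots,\xi_r$ of $K^{\mathfrak S}$ over $\Bbbk$. Choose $\omega_1,\dots,\omega_r\in\mathcal A^{\mathfrak S}$ with linearly independent leading exponents; orbit sums of lattice elements will do. There is a common denominator $0\neq\beta\in\mathcal B_s$ with $\xi_j\beta,\omega_j\beta\in\mathcal B_s$.

Consider the products of $l$ factors from $\{\beta,\xi_j\beta\}$. They all have the same leading exponent. Up to a common factor, their leading coefficients span a product of $l$ translates of the space $\langle1,\xi_1,\dots,\xi_r\rangle_\Bbbk$. Each translate of $(\xi_j)$ is a system of local coordinates at a general point of the fibre of $w$. So the product contains all $l$-jets at that point, and has dimension at least $\binom{l+r}r$.

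The products of $l$ factors from $\{\beta,\omega_j\beta\}$ have $\binom{l+r}r$ different leading exponents. Multiplying the two kinds of products, we get
$$\dim_\Bbbk\mathcal B_{2sl}\ge\binom{l+r}{r}^2.\tag{5.3}$$

*Specialization.* Give complex values to the sums $w_i$ other than $\zeta$. Then $\mathcal A$ becomes a skew group ring $\bar{\mathcal A}$ over the field $\Bbbk_0$ of elliptic functions of $\zeta$. For $a\in Q_l$ let $\pi(a)\in\bar{\mathcal A}$ be the restriction of $\rho(a)t^{-l}$.

We choose the values outside a countable union of proper subvarieties. This ensures that all the countably many operators used below have restrictions, that nonzero ones stay nonzero, and that $\Bbbk$-independent ones stay $\Bbbk_0$-independent.

For homogeneous $a,a'$ we have $\pi(aa')=\pi(a)\pi_l(a')$, where $\pi_l(a')$ depends only on $a'$ and $l=\deg a$. So the kernel of $\pi$ is a graded right ideal. If it were nonzero, Lemma 4.2 would give
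$$\dim_{\mathbb C}\pi(Q_l)=O(l^{\,n-2}).$$

Write the given functions of $\zeta$ as $\rho(b_j)\rho(b)^{-1}$, with $b,b_j\in Q$ of one degree. These functions are central. By (5.3) there are $\binom{l+r}r^2$ elements of $Q_{2sl}$ whose images are independent over $\Bbbk$. Multiply them on the left by the ordered monomials of degree $l$ in $b,b_1,\dots,b_{c-1}$. The images of these products under $\pi$ are independent over $\mathbb C$. Their degree is linear in $l$, and their number grows like $l^{2r+c-1}=l^{n-1}$. Hence $\pi$ is injective.

*The isomorphism.* The rule $ab^{-1}\mapsto\pi(a)\pi(b)^{-1}$ embeds $F_{n,k}$ in $(\operatorname{Frac}\bar{\mathcal A})^{\mathfrak S}$. The field $\Bbbk_0$ is finite over $F_{n,k}\cap\Bbbk_0$, so $F_{n,k}\Bbbk_0$ is a skew field.

By Galois descent, $(\operatorname{Frac}\bar{\mathcal A})^{\mathfrak S}$ is generated over $\Bbbk_0$ by the restrictions of
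$$\sum_ap(\mu_a),\qquad\sum_{a\ne b}p(\mu_a)p'(\mu_b)u_{ab}.$$
Here we take all columns, and $p,p'$ run over a basis of $\mathbb C[E\setminus0]$. Each of these elements $\xi$ satisfies an equation $\xi\beta=\alpha$ with $\alpha,\beta\in\mathcal B_l$ and $\beta\ne0$. Restricting these equations gives $F_{n,k}\Bbbk_0=(\operatorname{Frac}\bar{\mathcal A})^{\mathfrak S}$.

Finally, let $\Bbbk'\supset\Bbbk_0$ be the field of elliptic functions of the $w_i/m_i$, for $w_i$ in $\zeta$. Over $\Bbbk'$, translation by $-w_i/m_i$ identifies every column with $E_0^{m_i}$. ∎

## 6. The elliptic Noether problem and the main theorem

Propositions 5.3 and 5.4 express $F_{n,k}$ through the skew fields $\mathcal S_m$. To decompose these, we separate variables in one algebra in two different ways.

**Theorem 6.1.** *For every $m\ge2$, $\ \mathcal S_m\cong\operatorname{Frac}(\mathcal S^{\otimes(m-1)})$.*

**Proof.** Take $n=2m-1$ and $k=n-2$. Then $c=1$, $r=m-1$ and $d=m$. The interior lattice points of the triangle are $(2j-1,j)$ for $1\le j<m$. They are primitive, so all $m_i\le2$ by Lemma 3.3. Propositions 5.3 and 5.4 give
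$$F_{n,n-2}\cong\operatorname{Frac}(\mathcal S^{\otimes(m-1)}).$$
By Proposition 5.4, it now suffices to construct a complete separated homomorphism of the same algebra with a single column of size $m$.

*The homomorphism.* Let $W$ be the space (2.3) of type $(2,1)$ with $A'=1$ and $B'=e(-\tau)$. It is spanned by the functions $y\mapsto\theta(y+s)\theta(y-s)$. Let $L_a(z)$ be the operators of Lemma 3.1 for the family $T_{\lambda_1},\dots,T_{\lambda_m}$, and put
$$X(z)=\sum_a\prod_{b\ne a}\theta(z-\lambda_b)\,L_a(z):\ W\to\mathcal D .$$
We claim that, for $u=z_2-z_1$,
$$X(z_1)X(z_2)R(u)=\varphi(u,\hbar)X(z_2)X(z_1).\tag{6.1}$$

Expand the left side by (3.2). The coefficients of $L_a(z_2)L_a(z_1)$ clearly agree. For $a\ne b$, the coefficients of $L_a(z_2)L_b(z_1)$ agree because
$$\begin{aligned}&\varphi(\lambda_{ab},u)\,\theta(z_1-\lambda_b)\theta(z_2-\lambda_a+\hbar)+\varphi(\lambda_{ba},\hbar)\,\theta(z_1-\lambda_a)\theta(z_2-\lambda_b+\hbar)\\&\qquad=\varphi(u,\hbar)\,\theta(z_2-\lambda_b)\theta(z_1-\lambda_a+\hbar).\end{aligned}$$
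To check this, fix $u$. All three terms are theta functions of degree two in $z_1$, whose zeros sum to $\lambda_a+\lambda_b-u-\hbar$. The identity holds at $z_1=\lambda_a$ and at $z_1=\lambda_b$, so it holds identically.

Put $z_0=(2\sum\lambda_a-x)/n$ and $g(y)=X(z_0-y)$. In the variables $\mu_a=\lambda_a-z_0$, with sum $w$, we have
$$g(y)f=(-1)^{m-1}\sum_a\frac{\prod_{b\ne a}\theta(y+\mu_b)}{\Delta_a(\mu)}\,f\Big(\frac y2+\mu_a-w\Big)\,T_aU,\qquad f\in W.\tag{6.2}$$
Here $U$ translates all $\mu_a$ by $\eta=\hbar/n$, since each term shifts $z_0$ by $-\eta$.

As a function of $y$, $g$ satisfies (2.3) with $k=2$ and $V'=W^*$, where $A',B'$ are constant multiples of $A^T,B^T$. So $g\in\tilde V\otimes\mathcal D$, where $\tilde V$ has type $(n,2)$.

The product $G=g\otimes g$ satisfies $G(y_1,y_2-\eta)=X(z_1)X(z_2)$, where $z_j=z_0-y_j$ is substituted after multiplication. Take (2.4) for $\tilde V$ with spectral parameters $\hbar$ and $0$. Its right side is
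$$-\varphi(y_2-y_1,\hbar)\,G(y_1,y_2-\eta)+R'(y_2-y_1)\,G(y_2,y_1-\eta).$$
This vanishes by (6.1), since $R'$ is the transpose of the $R$-matrix of $W$. Thus $R(-\hbar)G=0$. By transposition, $g$ defines a homomorphism $\rho$ of the algebra (2.2) of the space $\tilde V^*$, which has type $(n,n-2)$.

*Separation.* Up to an elliptic factor, the coefficient of $T_aU$ in (6.2) is
$$\Delta_a^{-1}\,\theta(w-\mu_a)^2\prod_{b\ne a}\theta(\mu_b)\sim\Theta\,h(\mu_a).$$
Its quadratic form is $q_a(\mu,\mu)=(1-m)\mu_a^2-2w\mu_a+2w^2$. The translation $T_aU$ shifts $\mu_b$ by $\eta$ for $b\ne a$, and shifts $w$ by $(1-m)\eta$. So $q_b(\mu,s_a)=(1-2m)\eta w$ for all $a\ne b$, and (5.2) holds. Hence $\rho$ is separated.

*Completeness.* Evaluating (6.2) at $y=-\mu_b$ shows that the $m$ coefficient vectors are linearly independent. So the $K$-span of $\rho(\tilde V^*)U^{-1}$ is $\bigoplus Kt_a$, with $t_a$ as in Lemma 5.2.

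For $y\in\mathbb C$ consider the element of $\Bbbk\otimes W$ given by
$$f_y(s)=\frac{\theta(s+y/2+w)\,\theta(s-y/2-w)}{\theta(y/2+w)^2}.$$
Then $g(y)f_y\in\Bbbk\rho(\tilde V^*)$, and
$$g(y)f_y=(-1)^{m-1}\,\frac{\prod_b\theta(y+\mu_b)}{\theta(y/2+w)^2}\ \sum_a\frac{\theta(\mu_a-2w)}{\Delta_a(\mu)}\,T_aU .$$
The sum does not depend on $y$. So the ratios of the prefactors for different $y$ lie in $D_\rho$. They generate $K^{\mathfrak S}$ over $\Bbbk$, and Lemma 5.2 applies. ∎

**Theorem 6.2.** *Let $n>k\ge1$ be coprime and let $2\hbar\notin\Gamma$. Put $c=\gcd(n,k+1)$ and $r=(n-c)/2$. Let $F_{n,k}$ be the function skew field of $Q_{n,k}(E,\hbar/n)$, and let $Z$ be its centre.*

1. *If $c=1$, then $F_{n,k}\cong\operatorname{Frac}(\mathcal S^{\otimes r})$. In particular, $\mathcal S\cong F_{3,1}$.*
2. *For any $c$ there is a finite field extension $Z'/Z$ such that*
$$F_{n,k}\otimes_ZZ'\cong\operatorname{Frac}\big(\mathcal S^{\otimes r}\otimes\mathbb C(E^{c-1})\big).$$

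**Proof.** By Lemmas 3.3 and 5.1 and Proposition 5.3, the main chain satisfies the hypotheses of Proposition 5.4. By Theorem 6.1, the larger skew field in that proposition is $\operatorname{Frac}(\mathcal S^{\otimes r}\otimes\Bbbk')$. If $c=1$, then $\Bbbk'=\mathbb C$, which proves the first part.

In general put $Z'=Z\Bbbk'$. This is a field, finite over $Z$. The ring $F_{n,k}\otimes_ZZ'$ is simple and maps onto $F_{n,k}\Bbbk'$, so the map is an isomorphism. ∎

## 7. Conclusion

Fix $E$ and $\hbar$. By Theorem 6.2, all noncommutative projective spaces $Q_{n,k}$ with the same $n$ and $\gcd(n,k+1)=1$ are birational to each other and to a product of Sklyanin planes. For prime $n$ this covers every $k$ except $k=n-1$, where the algebra is commutative. The separated variables are explicit: each interior lattice point of the triangle with vertices $(0,0)$, $(n,d)$, $(0,1)$ gives one degree of freedom.

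Three questions remain. For $c>1$ we obtain the isomorphism only after a finite extension of the centre, as in [GK2], and we do not know whether the extension can always be omitted. We have not treated the values $2\hbar\in\Gamma$. We have also not studied how much of the pair $(E,\hbar)$ can be recovered from the skew field.
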